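\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\divv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A sharp uniqueness threshold for anisotropic nonlinear Fokker--Planck--Kolmogorov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study distributional probability solutions to the nonlinear Fokker--Planck--Kolmogorov equation $\partial_tu=\partial_{ij}A_{ij}(u)$. For the anisotropic porous medium equation $\partial_tu=\sum_i\partial_{ii}u^{m_i}$ with $1<m_1<\dots<m_d$, we prove that they are unique if and only if $\sum_i(m_d-m_i)\le1$. If this condition holds, every initial probability density has exactly one solution. If it fails, every bounded one has infinitely many. The uniqueness part holds for general, possibly degenerate and non-commuting matrices $A(r)$ under an anisotropic form of McCann's condition. It requires no boundedness, energy or entropy condition on the solutions. Uniqueness is proved by optimal partial transport, non-uniqueness by convex integration.
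\end{abstract}

\section{Introduction}
Let $d\ge2$ and let $A$ be an increasing map from $[0,\infty)$ to the symmetric $d\times d$ matrices with $A(0)=0$. This paper concerns the Cauchy problem
\begin{equation}\label{FPK}
\partial_tu=\partial_{ij}A_{ij}(u),\qquad u(0,x)\,dx=\nu,
\end{equation}
for curves of probability densities on $\R^d$ (repeated indices are summed). With $a(r):=A(r)/r$, this is the Fokker--Planck--Kolmogorov equation (FPK equation) with Nemytskii-type diffusion matrix $a(u)$. It governs the time marginals of the McKean--Vlasov equation
\begin{equation}\label{MV}
dX_t=\sqrt{2a(u(t,X_t))}\,dW_t,\qquad \mathrm{Law}(X_t)=u(t,x)\,dx .
\end{equation}
The model case is the anisotropic porous medium equation
\begin{equation}\label{APME}
\partial_tu=\sum_{i=1}^d\partial_{ii}u^{m_i},
\end{equation}
for which we write $M:=\max_im_i$ and $\bar m:=\frac1d\sum_im_i$. It\^o's formula leads from \eqref{MV} to \eqref{FPK} only in the sense of distributions. It gives no bound on $u$, no gradient and no entropy inequality. So for probability the relevant question is whether \eqref{FPK} is well-posed in this very large class.

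For scalar nonlinearities $A(r)=\beta(r)I$, uniqueness of distributional solutions goes back to Brezis and Crandall \cite{BC} and Pierre \cite{Pi}. Dahlberg and Kenig \cite{DK} showed that all nonnegative distributional solutions to $\partial_tu=\Delta u^m$, $m>1$, are continuous, so that no boundedness assumption is needed there. Very recently, Barbu, Li and R\"ockner \cite{BLR} proved uniqueness of bounded distributional solutions for diffusion terms $a_{ij}(x)\beta(x,u)$. In all these works the nonlinearity is scalar, and the proofs invert one fixed elliptic operator. For matrix nonlinearities, Barbu and R\"ockner \cite{BR} constructed a semigroup of solutions, and Chen and Perthame \cite{CP} proved uniqueness of entropy solutions. For \eqref{APME}, Song and Jian \cite{SJ} and Feo, V\'azquez and Volzone \cite{FVV} developed a theory of continuous and finite energy solutions in the range $M<\bar m+2/d$. These results do not say whether there are further distributional solutions.

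Where uniqueness is not available, one can try to select a flow of solutions. Rehmeier \cite{Re} does this for compact solution sets and shows that the flow is then unique exactly when the solutions are. Such flows are the input for the construction of nonlinear Markov processes in \cite{RR}. The Nemytskii-type applications in \cite{Re} allow a dependence on the density only in the drift, and the relation between selected flows and the semigroup of \cite{BR} is left open there. This leads to the question whether, for a diffusion matrix depending on the density, there is anything to select.

We show that the answer depends on the amount of anisotropy, and we find the exact threshold for \eqref{APME}. If $1<m_1<\dots<m_d$, probability solutions are unique if and only if
\begin{equation}\label{threshold}
\sum_{i=1}^d(M-m_i)\le1,\qquad\text{that is,}\qquad M\le\bar m+\frac1d .
\end{equation}
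In the plane the condition is $|m_1-m_2|\le1$. Thus $\partial_tu=\partial_{11}u^2+\partial_{22}u^3$ is well-posed, whereas $\partial_tu=\partial_{11}u^2+\partial_{22}u^{7/2}$ has infinitely many probability solutions from every bounded initial density, however smooth. The second equation lies inside the range of \cite{FVV}, so the threshold is not visible in the energy theory.

Our main results are Theorems \ref{Thm-1} and \ref{Thm-2}, and the dichotomy is Corollary \ref{Cor-APME}. Theorem \ref{Thm-1} gives uniqueness and $L^1$-contraction for general $A$ when \eqref{threshold} holds for the eigenvalues of $rA(r)^{-1}A'(r)$. Its proof starts from the computation behind the Wasserstein contractivity of the isotropic equation \cite{Mc,Ot,CMV}. For anisotropic $A$, a fixed quadratic cost is adapted to only one value of the density. We therefore let the cost depend on a smooth comparison solution, and use the optimal partial transport of Caffarelli and McCann \cite{CM} with a price for untransported mass that tends to zero. In this limit the errors caused by the variable cost disappear, and an $L^1$-estimate remains. The exponent in \eqref{threshold} enters through $(u\det A(u))^{1/d}=u^{\bar m+1/d}$, a quantity known from Aleksandrov--Krylov type estimates \cite[Ch.~6]{BKRS} and from Serre's compensated integrability \cite{Se}.

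Theorem \ref{Thm-2} is the non-uniqueness statement. It uses convex integration in the manner of M\"uller and \v{S}ver\'ak \cite{MS} and De Lellis and Sz\'ekelyhidi \cite{DS}, with an unbounded construction related to Faraco's staircase laminates \cite{Fa}. These were applied to the $p$-Laplace equation by Colombo and Tione \cite{CT}. L\"u \cite{Lu} obtained non-uniqueness for nonlinear FPK equations by constructing a rough drift together with the solutions. Here the equation is given and has no drift.

Section 2 fixes notation and the notion of solution. Section 3 contains the two theorems and their proofs. In Section 4 we apply them to \eqref{APME}, to flows and to \eqref{MV}, and say which cases remain open. Appendix A constructs the comparison solutions, and Appendix B supplies the facts on partial transport.

\section{Notation and definitions}
\subsection{Notation}
$\cP$ is the space of probability measures on $\R^d$ with the weak topology, and $\cP_\ll$ is the subset of absolutely continuous ones. Symmetric matrices are ordered as quadratic forms, and $P:H=\tr(PH)$. For $P,H\ge0$ the inequality between arithmetic and geometric mean gives
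\begin{equation}\label{AMGM}
P:H\ge d\,(\det P\det H)^{1/d}.
\end{equation}
For a semiconvex or semiconcave function $\phi$, $D^2\phi$ is the Hessian in the sense of Aleksandrov. Almost everywhere it equals the density of the absolutely continuous part of the distributional Hessian, and also the approximate derivative of $\nabla\phi$, see \cite[Ch.~6]{EG}. A \emph{cube} is a set $Q_r(t,x)=(t-r^2,t+r^2)\times(x+(-r,r)^d)$. Lebesgue points in $\R^{1+d}$ refer to these cubes.

\subsection{Definitions: probability solutions and local exponents}
Fix $T>0$. Throughout, $A$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$, $A(0)=0$, and $A'(r)$ is positive definite for $r>0$.

\begin{dfn}\label{Def-sol}
A \emph{probability solution} to \eqref{FPK} with initial datum $\nu\in\cP$ is a continuous curve $(\mu_t)_{t\in[0,T]}$ in $\cP$ such that $\mu_t=u(t,x)dx$ for a.e.\ $t$, $A(u)\in L^1((0,T)\times\R^d)$, and
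\begin{equation}\label{weak}
\int\varphi\,d\mu_t-\int\varphi\,d\nu=\int_0^t\!\!\int A(u):D^2\varphi\,dx\,d\tau\qquad\text{for all }\varphi\in C_c^2(\R^d),\ t\in[0,T].
\end{equation}
\end{dfn}

This is the class used in \cite[Hypothesis 2.1]{BR} to pass from \eqref{FPK} to \eqref{MV}. By a cutoff, \eqref{weak} extends to $\varphi\in C_b^2(\R^d)$.

\begin{rem}\label{Rem-version}
Let $u\ge0$ satisfy $\int u(t)dx\le1$ for a.e.\ $t$ and $A(u)\in L^1$. Suppose that \eqref{FPK}, including the initial datum $\nu\in\cP$, holds against test functions in $C_c^\infty([0,T)\times\R^d)$. Then $u(t)dx$ has a vaguely continuous version satisfying \eqref{weak}, see \cite[Lemma 2.3]{Re}. Letting $\varphi\uparrow1$ shows that this version is a probability solution.
\end{rem}

A \emph{regular solution} is a bounded classical solution $\bar u$ to $\partial_t\bar u=\partial_{ij}A_{ij}(\bar u)$ on $[0,T]\times\R^d$ such that $\inf\bar u>0$ and $\partial_t\bar u,\nabla\bar u,D^2\bar u$ are bounded and continuous. The next lemma follows from standard parabolic theory and is proved in Appendix A.

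\begin{lem}\label{Lem-ex}
\begin{enumerate}
\item[(i)] For $\eps>0$ and $0\le f\in C_c^\infty(\R^d)$ there is a regular solution with $\bar u(0)=\eps+f$, $\eps\le\bar u\le\eps+\|f\|_\infty$ and $\int(\bar u(t)-\eps)dx\le\int f\,dx$ for all $t$.
\item[(ii)] Let $A'$ be bounded near $0$ and let $u_0$ be a bounded probability density. Then there are a bounded probability solution $u$ with initial datum $u_0dx$ and an open set $\Omega\subseteq(0,T)\times\R^d$ such that $u$ is continuous and positive on $\Omega$ and vanishes a.e.\ outside $\Omega$.
\end{enumerate}
\end{lem}

The \emph{local exponents} $m_1(r),\dots,m_d(r)$ of $A$ are the eigenvalues of $rA(r)^{-1}A'(r)$, $r>0$. They are real and positive. Their mean is denoted by $\bar m(r)$. For \eqref{APME} they are the constants $m_i$.

\medskip
\noindent\textbf{Assumption M.} There are constants $1-\frac1d<m_*\le m^*<\infty$ such that for all $r>0$ and all $i$
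$$m_*\le m_i(r)\le m^*\qquad\text{and}\qquad m_i(r)\le\bar m(r)+\frac1d .$$
For scalar nonlinearities the last inequality is automatic, and the lower bound is a strict form of McCann's condition \cite{Mc}.

\section{Main results and proofs}
\begin{theorem}\label{Thm-1}
Let Assumption M hold, and let $\mu,\mu'$ be probability solutions to \eqref{FPK} with initial data $u_0dx,\,u_0'dx\in\cP_\ll$. Then $\mu_t,\mu'_t$ have densities $u(t),u'(t)$ for every $t\in[0,T]$, and
$$\int(u(t)-u'(t))_+\,dx\le\int(u_0-u_0')_+\,dx .$$
In particular, there is at most one probability solution for each $\nu\in\cP_\ll$.
\end{theorem}

\begin{theorem}\label{Thm-2}
Let $m_1,\dots,m_d\ge1$, and let $1=\alpha_1<\dots<\alpha_k=M$ be the distinct elements of $\{1,m_1,\dots,m_d\}$. Suppose that
\begin{equation}\label{super}
\sum_{j=2}^k(M-\alpha_j)>1 .
\end{equation}
Then for every bounded probability density $u_0$, equation \eqref{APME} has infinitely many probability solutions with initial datum $u_0dx$. A sequence of them converges weakly in $L^M((0,T)\times\R^d)$ to a function which is not a solution.
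\end{theorem}

\subsection{Uniqueness}
Assumption M is used only through the following inequality.

\begin{lem}\label{Lem-alg}
Let Assumption M hold. For $r,s>0$ put
$$P:=a(s)^{-1/2}a(r)a(s)^{-1/2},\qquad X:=\Big(\frac rs\det P\Big)^{1/d},\qquad Y:=\Big(\frac sr\Big)^{1/d}.$$
There is $c_0=c_0(d,m_*,m^*)>0$ such that for all real $\eta$ with $|\eta|\le c_0/2$
$$\tr P+d+2\eta-(d+\eta)(X+Y)\le2\eta^2/c_0 .$$
\end{lem}
\begin{proof}
For $r=s$ the left-hand side is zero, so let $\rho:=r/s\ne1$. For $\xi\ne0$,
$$m_*\le\tau\frac{d}{d\tau}\log\big(A(\tau)\xi\cdot\xi\big)\le\bar m(\tau)+\frac1d,\qquad\tau\frac d{d\tau}\log\det A(\tau)=d\,\bar m(\tau).$$
Let $b$ be the mean of $\bar m(\tau)-1+1/d$ between $s$ and $r$ with respect to $d\tau/\tau$. Then $0<m_*-1+1/d\le b\le m^*$. Each eigenvalue of $P$ is a quotient $(a(r)\xi\cdot\xi)/(a(s)\xi\cdot\xi)$. Integration therefore shows that these eigenvalues are $\rho^{e_1},\dots,\rho^{e_d}$ with
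$$-\frac1d\le e_i\le b,\qquad\sum_ie_i=db-1 .$$
In particular $X=\rho^b$ and $Y=\rho^{-1/d}$. Let $\ell$ be the affine function that agrees with the convex function $e\mapsto\rho^e$ at $-1/d$ and $b$. Then
$$\tr P+d\,\ell(0)\le\sum_i\ell(e_i)+d\,\ell(0)=d\,\ell(b)+d\,\ell(-1/d)=d(X+Y).$$
With $\theta:=1/(1+db)$ we have $\ell(0)=\theta X+(1-\theta)Y$ and $\theta\log X+(1-\theta)\log Y=0$. Hence $\ell(0)-1=\theta\Phi(X)+(1-\theta)\Phi(Y)$, where $\Phi(X):=X-1-\log X\ge0$. Since $\theta$ stays away from $0$ and $1$, there is $c_0>0$ with
$$\tr P+d-d(X+Y)\le-c_0\big(\Phi(X)+\Phi(Y)\big).$$
For $|\sigma|\le1/2$ we have $\sup_{X>0}[\sigma(X-1)-\Phi(X)]=-\sigma-\log(1-\sigma)\le\sigma^2$. With $\sigma=-\eta/c_0$ this gives $\eta(1-X)\le c_0\Phi(X)+\eta^2/c_0$, and likewise for $Y$. Adding the three inequalities proves the claim.
\end{proof}

Next we introduce the transport problem. Let $g$ be a uniformly positive definite matrix field of class $C_b^2(\R^d)$ and put
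$$c(x,y):=\tfrac12\,g(y)(x-y)\cdot(x-y).$$
We write $c_{xx},c_{xy},c_{yy}$ for the matrices of second derivatives. Let $\mu\in\cP$, and let $\bar u$ be a bounded continuous function on $\R^d$ with $\inf\bar u>0$. A \emph{plan} is a measure $\pi$ on $\R^d\times\R^d$ whose marginals satisfy $\pi_1\le\mu$ and $\pi_2\le\bar u\,dx$. For $\kappa>0$ set
$$D_\kappa:=\inf_\pi\Big\{\int c\,d\pi+\kappa\big(1-\pi(\R^{2d})\big)\Big\}\in[0,\kappa].$$
A pair $(\phi,\psi)$ of bounded continuous functions is \emph{admissible} if $\phi\le\kappa$, $\psi\ge0$ and $\phi(x)-\psi(y)\le c(x,y)$ for all $x,y$. The following facts are proved in Appendix B.

\begin{lem}\label{Lem-OT}
There are $C,\kappa_0>0$, depending only on the bounds for $g$ and $\bar u$, such that the following holds for $\kappa\le\kappa_0$.
\begin{enumerate}
\item[(i)] There is an optimal plan $\pi$, and $\int c\,d\pi\le2D_\kappa-D_{2\kappa}$.
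\item[(ii)] $D_\kappa$ is the maximum of $\int\phi\,d\mu-\int\psi\bar u\,dx$ over all admissible pairs. There is a maximizer with $0\le\phi,\psi\le\kappa$ and $\|\psi\|_1\le C$ such that $\phi-C|x|^2/2$ is concave and $\psi+C|y|^2/2$ is convex.
\item[(iii)] $D_\kappa/\kappa\to(\mu-\bar u\,dx)_+(\R^d)$ as $\kappa\to0$.
\item[(iv)] Let $\mu=u\,dx$, $E:=\{0<\phi<\kappa\}$ and $F:=\{0<\psi<\kappa\}$. The restriction $\pi'$ of $\pi$ to $E\times F$ has marginals $1_Eu\,dx$ and $1_F\bar u\,dx$. For $\pi'$-a.e.\ $(x,y)$ we have $|x-y|^2\le C\kappa$, the matrices $H:=c_{xx}-D^2\phi(x)$ and $H':=c_{yy}+D^2\psi(y)$ are nonnegative, and
$$\det H\ge|\det c_{xy}|\,\frac{u(x)}{\bar u(y)},\qquad\det H'\ge|\det c_{xy}|\,\frac{\bar u(y)}{u(x)} .$$
\end{enumerate}
\end{lem}

The main step is a comparison of arbitrary solutions with regular ones.

\begin{prop}\label{Prop-Kato}
Let Assumption M hold. If $\mu$ is a probability solution with any initial datum $\nu\in\cP$ and $\bar u$ is a regular solution, then
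$$(\mu_t-\bar u(t)dx)_+(\R^d)\le(\nu-\bar u(0)dx)_+(\R^d),\qquad t\in[0,T].$$
\end{prop}
\begin{proof}
Put $g(t,y):=e^{-Lt}a(\bar u(t,y))^{-1}$, with $L$ so large that $\partial_tg\le0$. Let $D_\kappa(t)$ be the value of the transport problem for $g(t,\cdot)$, $\mu_t$ and $\bar u(t)$. Below, $\kappa$ is small. The constants $C$ may depend on $A$, $\bar u$ and $T$, but not on $t$ or $\kappa$.

\emph{Step 1: the time derivative.} Let $(\phi,\psi)$ be the maximizer of Lemma \ref{Lem-OT} at time $t$. The cost does not increase in time, so this pair is admissible at each time $t'<t$. Hence
$$D_\kappa(t)-D_\kappa(t')\le\int\phi\,d(\mu_t-\mu_{t'})-\int\psi\,\big(\bar u(t)-\bar u(t')\big)dx .$$
Insert mollifications of $\phi$ into \eqref{weak}. Their Hessians are at most $CI$ and converge a.e.\ to $D^2\phi$. Since $0\le A(u)\in L^1$, Fatou's lemma gives
\begin{equation}\label{increment}
D_\kappa(t)-D_\kappa(t')\le\int_{t'}^t\!\!\int A(u):D^2\phi\,dx\,d\tau-\int_{t'}^t\!\!\int\psi\,\partial_{ij}A_{ij}(\bar u)\,dx\,d\tau .
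\end{equation}
The right-hand side is at most $C\int_{t'}^t(1+\|A(u(\tau))\|_1)d\tau$. So $D_\kappa$ is the sum of an absolutely continuous and a nonincreasing function. It is differentiable a.e., and $D_\kappa(t)-D_\kappa(0)\le\int_0^tD_\kappa'\,d\tau$.

Now let $t$ be a point of differentiability such that $\mu_t=u(t)dx$ and $t$ is a Lebesgue point of the $L^1(\R^d)$-valued map $\tau\mapsto A(u(\tau))$. Almost every $t$ has these properties. Divide \eqref{increment} by $t-t'$ and let $t'\uparrow t$. The time averages of $A(u)$ converge in $L^1$, and a.e.\ along a subsequence. As $CI-D^2\phi\ge0$, Fatou's lemma applies again to the first term.

The second term converges because $\psi\in L^1$. The singular part of the distributional Hessian of $\psi$ is nonnegative. So for standard cutoff functions $\chi_R\uparrow1$,
$$\int\psi\,\partial_{ij}\big(\chi_RA_{ij}(\bar u)\big)dx\ge\int\chi_R\,A(\bar u):D^2\psi\,dx .$$
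We have $D^2\psi=0$ a.e.\ outside $F$, and $F$ has finite measure by Lemma \ref{Lem-OT}(iv). Hence we can let $R\to\infty$ by Fatou's lemma. Since also $D^2\phi=0$ a.e.\ outside $E$, we obtain, with all functions taken at time $t$,
\begin{equation}\label{derivative}
D_\kappa'(t)\le\int\Big[a(u(x)):D^2\phi(x)-a(\bar u(y)):D^2\psi(y)\Big]\,d\pi'(x,y).
\end{equation}
Each of the two terms in the bracket is bounded above by a $\pi'$-integrable function, so they may be combined in this way.

\emph{Step 2: a pointwise estimate.} Fix a pair $(x,y)$ as in Lemma \ref{Lem-OT}(iv). Write $h:=x-y$, $r:=u(x)>0$, $s:=\bar u(y)$ and $g=g(t,y)$, so that $g^{-1}=e^{Lt}a(s)$. With $B_{il}:=-\partial_lg_{ij}\,h_j$, differentiation gives
$$c_{xx}=g,\qquad c_{xy}=-(g+B),\qquad c_{yy}=g+B+B^{\mathsf T}+O(|h|^2).$$
Define $\eta$ by $d+\eta=d\det(I+g^{-1}B)^{1/d}$. Then $\eta=\tr(g^{-1}B)+O(|h|^2)$. Consequently $|\eta|\le C|h|\le C\sqrt\kappa$ and
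$$g^{-1}:c_{yy}\le d+2\eta+C|h|^2 .$$
In the notation of Lemma \ref{Lem-alg}, inequality \eqref{AMGM} and the bounds for $\det H$ and $\det H'$ yield
\begin{align*}
e^{Lt}a(r):D^2\phi(x)&=e^{Lt}a(r):(g-H)\le\tr P-(d+\eta)X,\\
-e^{Lt}a(s):D^2\psi(y)&=g^{-1}:(c_{yy}-H')\le d+2\eta-(d+\eta)Y+C|h|^2 .
\end{align*}
By Lemma \ref{Lem-alg}, for small $\kappa$ the sum is at most $C|h|^2\le Cc(x,y)$.

\emph{Step 3: the limit $\kappa\to0$.} From \eqref{derivative}, Step 2 and Lemma \ref{Lem-OT}(i) we get $D_\kappa'\le C(2D_\kappa-D_{2\kappa})$ a.e. Thus
$$\frac{D_\kappa(t)}\kappa\le\frac{D_\kappa(0)}\kappa+2C\int_0^t\Big(\frac{D_\kappa(\tau)}\kappa-\frac{D_{2\kappa}(\tau)}{2\kappa}\Big)d\tau .$$
The integrand is bounded by $1$ in absolute value and tends to zero by Lemma \ref{Lem-OT}(iii). The same statement identifies the limits of the other two terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-1}]
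Let $\eps,\delta>0$ and choose $0\le f\in C_c^\infty(\R^d)$ with $\|f-\max(u_0,u_0')\|_1\le\delta$. Let $\bar u$ be the regular solution of Lemma \ref{Lem-ex}(i). By Proposition \ref{Prop-Kato}, the measures $(\mu_t-\bar u(t)dx)_+$ and $(\mu'_t-\bar u(t)dx)_+$ have mass at most $\delta$. As $\delta$ is arbitrary, $\mu_t$ and $\mu'_t$ have no singular part. Moreover,
$$\int\big(\max(u(t),u'(t))-\eps\big)_+dx\le\int(\bar u(t)-\eps)dx+2\delta\le\int\max(u_0,u_0')dx+3\delta .$$
Let $\eps,\delta\to0$ and subtract $\int u'(t)dx=\int u_0'dx=1$.
\end{proof}

\subsection{Non-uniqueness}
We work under the assumptions of Theorem \ref{Thm-2}. Condition \eqref{super} forces $k\ge3$, and is equivalent to
\begin{equation}\label{super2}
\sum_{j<k}(M-\alpha_j)>M .
\end{equation}
Put
$$L_1:=-\partial_t+\sum_{i:\,m_i=1}\partial_{ii},\qquad L_j:=\sum_{i:\,m_i=\alpha_j}\partial_{ii}\quad(j\ge2),\qquad p(r):=(r^{\alpha_1},\dots,r^{\alpha_k}).$$
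Then \eqref{APME} is the linear equation
\begin{equation}\label{linear}
\sum_{j=1}^kL_jv_j=0
\end{equation}
together with the constraint $v=p(v_1)$. Let $\Gamma:=p((0,\infty))$, $S_r:=\diag p(r)$ and
$$\cU:=\big\{v\in(0,\infty)^k:\ v_1<v_2^{1/\alpha_2}<\dots<v_k^{1/\alpha_k}\big\},\qquad J(v):=v_k-v_1^M .$$
The set $\cU$ is open, convex and invariant under all $S_r$, $r>0$, and $\Gamma\subseteq\partial\cU$. The function $J$ is positive on $\cU$, vanishes on $\Gamma$, and satisfies $J(S_rv)=r^MJ(v)$.

We call $y,y'\in\R^k$ \emph{linked} if $y_j=y_j'$ for some $j$. A \emph{slice} of a set is its intersection with a hyperplane $\{v_j=\mathrm{const}\}$. Solutions to \eqref{linear} can oscillate between any two linked points. The next lemma is the only place where \eqref{super2} is used.

\begin{lem}\label{Lem-stair}
There is a nonempty open set $\cV\subseteq\cU$, invariant under all $S_r$ and with convex slices, with the following property. If $f:\cV\to\R$ is convex on every slice and $0\le f\le J$, then $f\equiv0$.
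\end{lem}
\begin{proof}
We write points of $\R^k$ as $(w,z)\in\R^{k-1}\times\R$, and $p(r)=(q(r),r^M)$.

\emph{Step 1: one flight of stairs.} By \eqref{super2} there is $\gamma\in(\alpha_{k-1},M)$ with $\sum_{j<k}(\gamma-\alpha_j)>\gamma$. Choose $\tau_j\in(0,\gamma-\alpha_j)$ with $\sum_{j<k}\tau_j=\gamma$. Given $w^0\in(0,\infty)^{k-1}$, define for $l=1,\dots,k-1$
$$w^l_l:=w^{l-1}_l,\qquad w^l_j:=\exp\Big(\frac{\tau_l\alpha_j}{\gamma-\tau_j}\Big)w_j^{l-1}\quad(j\ne l).$$
Then $w_j^{k-1}=e^{\alpha_j}w^0_j$ for all $j$. Define $\hat w^l$ by
\begin{equation}\label{split}
w^{l-1}=e^{-\tau_l}w^l+(1-e^{-\tau_l})\hat w^l .
\end{equation}
We have $\hat w^l_l=w^l_l$. Since $\alpha_j<\gamma-\tau_j$, all coordinates of $\hat w^l$ are positive. Let $W$ be the finite set of all points $w^l$ and $\hat w^l$, including $w^0$. For $w\in W$ the ratios $w_j/w^0_j$ do not depend on $w^0$.

\emph{Step 2: choice of $w^0$.} Take $w^0_j:=e^{n\alpha_j^2}$ and $\rho_l:=e^{2n\alpha_l}$ for $1\le j,l<k$. The $j$-th coordinate of $\sum_l\theta_le^{-n\alpha_l^2}q(\rho_l)$ is
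$$w_j^0\sum_le^{-n(\alpha_j-\alpha_l)^2}\theta_l ,$$
and the matrix $(e^{-n(\alpha_j-\alpha_l)^2})_{j,l}$ tends to the identity as $n\to\infty$. So for a fixed large $n$ the vectors $q(\rho_l)$ form a basis, in which each $w\in W$ has positive coefficients of sum less than one. That is, $W$ lies in the interior of the simplex with vertices $0,q(\rho_1),\dots,q(\rho_{k-1})$. For small $\rho_0\in(0,\rho_1)$, it therefore lies in the interior $\Sigma$ of the simplex with vertices $q(\rho_0),\dots,q(\rho_{k-1})$.

\emph{Step 3: the set $\cV$.} Put $z_0:=\rho_{k-1}^M$ and $\cV_0:=\bigcup_{r>0}S_r(\Sigma\times(z_0,\infty))$. This set is open, and $\cV_0\subseteq\cU$ by Jensen's inequality. Define $\cV:=\bigcup_{i\ge0}\cV_i$, where
$$\cV_{i+1}:=\{\theta y+(1-\theta)y':\ 0<\theta\le1,\ y\in\cV_i\text{ and }y'\in\cV_i\cup\Gamma\text{ linked}\}\supseteq\cV_i .$$
Then $\cV\subseteq\cU$, $\cV$ is invariant under all $S_r$, and its slices are convex.

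Each $\cV_i$ is open, by induction. Indeed, let $y,y',\theta$ be as above with $y_j=y'_j$, and let $v$ be close to $\theta y+(1-\theta)y'$. There is $\tilde y'\in\cV_i\cup\Gamma$ close to $y'$ with $\tilde y'_j=v_j$; if $y'\in\Gamma$, move along $\Gamma$. Then $\tilde y:=(v-(1-\theta)\tilde y')/\theta$ is close to $y$ and linked to $\tilde y'$. So $v\in\cV_{i+1}$.

\emph{Step 4: an estimate on horizontal slices.} Let $f$ be as in the statement. Replacing it by the larger function $\sup_{r>0}r^{-M}f(S_r\,\cdot)$, which has the same properties, we may assume $f(S_rv)=r^Mf(v)$. Since $f\le J$ and $J=0$ on $\Gamma$, convexity gives
\begin{equation}\label{leaf}
f(\theta y+(1-\theta)y')\le\theta f(y)\qquad\text{for linked }y\in\cV,\ y'\in\Gamma\text{ and }0<\theta\le1 .
\end{equation}
For $N>z_0$ put $\lambda_N:=f(w^0,N)/N$. We claim that for fixed $w\in\Sigma$ and $z>z_0$,
\begin{equation}\label{horizontal}
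f(w,z)\le\lambda_N\big(z-\rho_0^M/2\big)\qquad\text{for all large }N.
\end{equation}
For $0\le l<k$ let $r_l:=\rho_l/w^0_1$. The points $S_{r_l}(w^0,N)$ and $p(\rho_l)$ have the same first coordinate. For large $N$ the segment between them contains a point
$$y^l=\theta_lS_{r_l}(w^0,N)+(1-\theta_l)p(\rho_l)\in\cV$$
with last coordinate $z$, where $0<\theta_l=O(1/N)$. By \eqref{leaf},
$$f(y^l)\le\theta_lr_l^MN\lambda_N=\lambda_N\big(z-(1-\theta_l)\rho_l^M\big)\le\lambda_N\big(z-\rho_0^M/2\big).$$
As $N\to\infty$, $y^l$ tends to $(q(\rho_l),z)$. So $(w,z)$ is eventually a convex combination of the points $y^l$. They lie in one slice, and \eqref{horizontal} follows.

\emph{Step 5: conclusion.} Fix $z>z_0$, and let $N$ be so large that \eqref{horizontal} holds for all $w\in W$. Put $N_l:=z+e^{\tau_1+\dots+\tau_l}(N-z)$ for $0\le l<k$. By \eqref{split},
$$(w^{l-1},N_{l-1})=e^{-\tau_l}(w^l,N_l)+(1-e^{-\tau_l})(\hat w^l,z),$$
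and the two points on the right are linked points of $\cV_0$. Using convexity $k-1$ times, we get
\begin{equation}\label{cycle}
\lambda_NN\le e^{-\gamma}f(w^{k-1},N_{k-1})+(1-e^{-\gamma})\lambda_N\big(z-\rho_0^M/2\big).
\end{equation}
Now $(w^{k-1},N_{k-1})=S_e(w^0,N')$ with $N':=e^{-M}N_{k-1}$. Because $\gamma<M$, we have $z<N'<N$ for large $N$. The convex function $\zeta\mapsto f(w^0,\zeta)-\lambda_N\zeta$ is nonpositive at $z$ and at $N$, hence at $N'$. So $f(w^{k-1},N_{k-1})\le\lambda_NN_{k-1}$. Since $e^{-\gamma}N_{k-1}+(1-e^{-\gamma})z=N$, inequality \eqref{cycle} gives
$$\lambda_NN\le\lambda_NN-\lambda_N(1-e^{-\gamma})\rho_0^M/2 .$$
Thus $\lambda_N=0$ for all large $N$. By \eqref{horizontal} and homogeneity, $f=0$ on $\cV_0$. By convexity and \eqref{leaf}, $f=0$ on every $\cV_i$.
\end{proof}

A \emph{perturbation} is a solution $V\in C_c^\infty(\R^{1+d};\R^k)$ to \eqref{linear}. This class is invariant under translations and parabolic dilations. Integrating \eqref{linear} in $x$, and testing it with $x_i^2$, we find
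\begin{equation}\label{means}
\int V_1(t,x)\,dx=0\quad\text{for all }t,\qquad\iint V_j\,dx\,dt=0\quad\text{for all }j .
\end{equation}

\begin{lem}\label{Lem-relax}
Let $\Omega\subseteq\R^{1+d}$ be open and let $v:\Omega\to\cV$ be continuous and integrable. For every $\delta>0$ and every finite set $\mathcal F\subseteq C_c^\infty(\R^{1+d})$ there is a perturbation $V$ supported in $\Omega$ such that $v+V$ takes values in $\cV$,
$$\int_\Omega J(v+V)\le\delta,\qquad\text{and}\qquad\Big|\int V_1\varphi\Big|\le\delta\quad\text{for }\varphi\in\mathcal F .$$
\end{lem}
\begin{proof}
Fix a cube $Q^*$. For $y\in\cV$ let $f(y)$ be the infimum of $|Q^*|^{-1}\int_{Q^*}J(y+V)$ over all perturbations $V$ supported in $Q^*$ for which $y+V$ takes values in $\cV$. Then $0\le f\le J$. Since $\cV$ is open and each $V$ has compact range, $f$ is upper semicontinuous.

\emph{Step 1.} We first prove the lemma with the weaker bound
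\begin{equation}\label{local}
\int_\Omega J(v+V)\le\int_\Omega f(v)+4\delta .
\end{equation}
Choose a bounded open set $\Omega'\subseteq\Omega$ with $\int_{\Omega\setminus\Omega'}J(v)\le\delta$, and put $\delta':=\delta/|\Omega'|$. Let $\zeta\in\Omega'$ be a Lebesgue point of $f(v)$, and take a perturbation which attains $f(v(\zeta))$ up to $\delta'$. If $Q$ is a sufficiently small cube centered at $\zeta$, the rescaled copy $V^Q$ of this perturbation satisfies
$$v+V^Q\in\cV\ \text{ on }Q,\qquad\int_QJ(v+V^Q)\le\int_Q\big(f(v)+2\delta'\big).$$
By Vitali's theorem, finitely many disjoint such cubes cover $\Omega'$ up to a set over which $J(v)$ has integral at most $\delta$. The sum $V$ of the corresponding $V^Q$ satisfies \eqref{local}.

On each cube, $V_1$ has mean zero and $V_1\ge-v_1$. Hence $|\int V_1\varphi|\le2\|v_1\|_1\max_Q\operatorname{osc}_Q\varphi$. This is at most $\delta$ if the cubes are chosen small enough.

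\emph{Step 2.} By Lemma \ref{Lem-stair}, it remains to show that $f$ is convex on slices. Let $y=\theta y'+(1-\theta)y''$ with $0<\theta<1$ and $y',y''\in\cV$, and suppose that $\omega:=y'-y''$ has $\omega_j=0$. Let $h$ be a smooth $1$-periodic function with mean zero and values in $[-\theta,1-\theta]$. Choose it equal to $1-\theta$ and to $-\theta$ on subsets of $[0,1]$ of measure at least $\theta-\delta$ and $1-\theta-\delta$, respectively.

Let $\xi$ be the variable $t$ if $j=1$, and a variable $x_i$ with $m_i=\alpha_j$ otherwise. No $L_l$ with $l\ne j$ differentiates in $\xi$. Let $\Psi_n$ be the periodic function of $\xi$ with mean zero and $L_j\Psi_n=h(n\xi)$. Then $\Psi_n$ and $\nabla_x\Psi_n$ are $O(1/n)$. Take $\chi\in C_c^\infty(Q^*;[0,1])$ with $\chi=1$ outside a subset of $Q^*$ of measure $\delta$, and put
$$V_l:=\omega_lL_j(\chi\Psi_n)\quad(l\ne j),\qquad V_j:=-\sum_{l\ne j}\omega_lL_l(\chi\Psi_n).$$
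Since the operators commute, $V$ is a perturbation. Moreover $V=\chi\,h(n\xi)\,\omega+O(1/n)$ uniformly. So $y+V$ stays within $O(1/n)$ of the segment $[y',y'']\subseteq\cV$.

For large $n$, Step 1 applied to $y+V$ on $Q^*$ gives $f(y)\le|Q^*|^{-1}\int_{Q^*}f(y+V)$. Let $n\to\infty$ and then $\delta\to0$. As $f$ is upper semicontinuous and bounded near the segment, we obtain $f(y)\le\theta f(y')+(1-\theta)f(y'')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-2}]
Choose a point $Z\in\cV$ with $Z_1=1$. Then $Z_j>1$ for $j\ge2$. Define $j(i)$ by $\alpha_{j(i)}=m_i$. Let $u^0$ and $\Omega$ be given by Lemma \ref{Lem-ex}(ii) for the datum $u_0$ and the modified equation
\begin{equation}\label{modified}
\partial_tu^0=\sum_iZ_{j(i)}\,\partial_{ii}(u^0)^{m_i}.
\end{equation}
The integrable map $v^0:=(Z_j(u^0)^{\alpha_j})_{j\le k}$ is continuous from $\Omega$ to $\cV$ and vanishes a.e.\ outside $\Omega$. It satisfies
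\begin{equation}\label{linweak}
\iint\Big(v_1\partial_t\varphi+\sum_iv_{j(i)}\partial_{ii}\varphi\Big)dx\,dt+\int u_0\,\varphi(0,\cdot)\,dx=0,\qquad\varphi\in C_c^\infty([0,T)\times\R^d).
\end{equation}
In the rest of the proof, norms and double integrals are taken over $(0,T)\times\R^d$.

Fix $\delta>0$ and a finite set $\mathcal F$ of test functions. Using Lemma \ref{Lem-relax}, we choose inductively perturbations $V^n$ supported in $\Omega$ and test functions $\varphi_n$, $n\ge1$. We require that $v^n:=v^{n-1}+V^n$ maps $\Omega$ into $\cV$ and that, with $u^n:=v^n_1$,
\begin{gather*}
\iint J(v^n)\le\frac1n,\qquad\Big|\iint V_1^n\varphi\Big|\le2^{-n}\delta\quad\text{for }\varphi\in\mathcal F\cup\{\varphi_1,\dots,\varphi_{n-1}\},\\
\|\varphi_n\|_{M/(M-1)}\le1,\qquad\iint u^n\varphi_n\ge\|u^n\|_M-\frac1n .
\end{gather*}
Every $v^n$ satisfies \eqref{linweak}. By \eqref{means}, $\int u^n(t)dx=1$ for a.e.\ $t$, and $I_0:=\iint v^n_k$ does not depend on $n$. Hence $I_0-1/n\le\|u^n\|_M^M\le I_0$.

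Let $u$ be the weak limit in $L^M$ of a subsequence of $(u^n)$. For every $n$,
$$\|u\|_M\ge\iint u\,\varphi_n\ge\|u^n\|_M-\frac1n-2^{-n}\delta .$$
So $\|u\|_M^M=I_0$, and by uniform convexity the subsequence converges strongly in $L^M$. Along it, $v_k^n=(u^n)^M+J(v^n)\to u^M$ in $L^1$. Since
$$(u^n)^{\alpha_j}\le v^n_j\le(v_k^n)^{\alpha_j/M},$$
also $v_j^n\to u^{\alpha_j}$ in $L^{M/\alpha_j}$. Thus $p(u)$ satisfies \eqref{linweak}. By Fatou's lemma $\int u(t)dx\le1$ for a.e.\ $t$, and $u^{m_i}\le u+u^M\in L^1$. By Remark \ref{Rem-version}, $u$ defines a probability solution to \eqref{APME} with initial datum $u_0dx$.

By construction, $|\iint(u-u^0)\varphi|\le\delta$ for $\varphi\in\mathcal F$, and $I_0$ does not depend on $\delta$ or $\mathcal F$. So some sequence of probability solutions converges weakly in $L^M$ to $u^0$.

Finally, $u^0$ does not solve \eqref{APME}. Otherwise, subtract the identities \eqref{weak} for \eqref{APME} and for \eqref{modified}, and insert $R^2\varphi(x/R)$ with $\varphi(x)=|x|^2$ near $0$. Letting $R\to\infty$ gives $\sum_i(Z_{j(i)}-1)\iint(u^0)^{m_i}=0$, which is false. In particular, the sequence has infinitely many distinct members.
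\end{proof}

\section{Applications}
\subsection{The anisotropic porous medium equation}
We use the following result of \cite[Sect.~3.2]{FVV}. Suppose that $1<m_i<\bar m+2/d$ for all $i$, and put $\vartheta:=d/(d(\bar m-1)+2)$. For every probability density $u_0$, equation \eqref{APME} has a nonnegative distributional solution $u\in C([0,\infty);L^1)$ of mass one with $u(0)=u_0$ and
\begin{equation}\label{smoothing}
\|u(t)\|_\infty\le C(d,m_1,\dots,m_d)\,t^{-\vartheta}.
\end{equation}
If $u_0$ is bounded, this solution is continuous for $t>0$. Since $\vartheta(M-1)<1$, estimate \eqref{smoothing} shows that $u^{m_i}\in L^1((0,T)\times\R^d)$. So $u$ is a probability solution.

\begin{kor}\label{Cor-APME}
Let $m_1,\dots,m_d>1$, and suppose that the exponents smaller than $M$ are pairwise distinct. This is automatic if $d=2$. For \eqref{APME}, the following are equivalent.
\begin{enumerate}
\item[(i)] $\sum_i(M-m_i)\le1$.
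\item[(ii)] For every $\nu\in\cP_\ll$ there is exactly one probability solution.
\item[(iii)] For some bounded initial density there are only finitely many probability solutions.
\end{enumerate}
If they hold, every probability solution, with arbitrary initial datum $\nu\in\cP$, has a density which is continuous for $t>0$ and satisfies \eqref{smoothing}.
\end{kor}
\begin{proof}
Condition (i) is Assumption M for \eqref{APME}. So (i) implies (ii) by Theorem \ref{Thm-1} and the existence result above. Clearly (ii) implies (iii). Under our hypothesis the sums in (i) and \eqref{super} coincide, so (iii) implies (i) by Theorem \ref{Thm-2}.

For the last statement, note that $\mu_\tau\in\cP_\ll$ for a.e.\ $\tau$. By uniqueness, $\mu$ agrees after such a time with the solution of \cite{FVV} starting from $\mu_\tau$. Letting $\tau\to0$ gives \eqref{smoothing}. Restarting from the densities $u(\tau)$, now known to be bounded, gives continuity.
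\end{proof}

Theorem \ref{Thm-1} is not restricted to diagonal matrices or to pure powers.

\begin{exa}
Let $A(r)=\sum_{l=1}^nr^{p_l}B_l$, where the matrices $B_l\ge0$ have a positive definite sum and need not commute. The local exponents lie between $\min_lp_l$ and $\max_lp_l$. Hence Assumption M holds if $\min_lp_l>1-\frac1d$ and $\max_lp_l-\min_lp_l\le\frac1{d-1}$. If moreover $\min_lp_l\ge1$, then by Lemma \ref{Lem-ex}(ii) every bounded initial density has exactly one probability solution.
\end{exa}

\subsection{Flows and McKean--Vlasov equations}
A \emph{flow} in $\cP_\ll$ is a family of $\cP_\ll$-valued probability solutions $\mu^{s,\nu}$, starting from $\nu\in\cP_\ll$ at time $s$, such that $\mu^{s,\nu}_t=\mu_t^{r,\mu_r^{s,\nu}}$ for $s\le r\le t$.

\begin{kor}
Let the exponents be as in Corollary \ref{Cor-APME}.
\begin{enumerate}
\item[(i)] If \eqref{threshold} holds, the solutions of \cite{FVV} form the only flow in $\cP_\ll$. For each $\nu\in\cP_\ll$, equation \eqref{MV} has a weak solution with initial law $\nu$ and $\mathbb E\int_0^T|a(u(t,X_t))|dt<\infty$. All such solutions have the same time marginals.
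\item[(ii)] If \eqref{threshold} fails and $\nu$ has a bounded density, then \eqref{MV} has infinitely many such weak solutions, with pairwise different curves of marginals. Moreover, the set of probability solutions starting from $\nu$ is not compact for pointwise convergence in $\cP$.
\end{enumerate}
\end{kor}
\begin{proof}
By It\^o's formula and the superposition principle \cite[Thm.~2.5]{Tr}, the marginal curves of these weak solutions are exactly the probability solutions, see \cite[Sect.~2]{BR}. So everything except the last sentence follows from Theorem \ref{Thm-1} and Corollary \ref{Cor-APME}.

Suppose the set in (ii) were compact. It would then be metrizable, because evaluation at rational times is continuous and injective. So a subsequence of the sequence in Theorem \ref{Thm-2} would converge at every time to a probability solution. By dominated convergence this solution would equal the weak limit in $L^M$, a contradiction.
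\end{proof}

Thus, below the threshold, every selection in the sense of \cite{Re} returns the same semigroup. Above it a selection is needed at every bounded initial density, and the compactness hypothesis of \cite[Thm.~3.1]{Re} can hold only after the class of solutions has been restricted.

\begin{rem}
Three questions are not settled here. First, if an exponent below $M$ is repeated or equals $1$, there is a gap between \eqref{threshold} and \eqref{super}. For the exponents $(m,m,M)$ with $m>1$ we obtain uniqueness if $M-m\le1/2$ and non-uniqueness if $M-m>1$. Secondly, for singular initial measures we obtain regularity but not uniqueness. Thirdly, the uniqueness statement for \eqref{MV} concerns the time marginals and not the law on path space.
\end{rem}

\appendix
\section{Auxiliary results and proofs}
\begin{proof}[Proof of Lemma \ref{Lem-ex}]
(i) Change $A'$ outside $[\eps,\eps+\|f\|_\infty]$ so that it is smooth on $\R$, uniformly positive definite and constant near $\pm\infty$. The Cauchy problem $\partial_t\bar u=\divv(A'(\bar u)\nabla\bar u)$, $\bar u(0)=\eps+f$, has a bounded classical solution with bounded H\"older continuous derivatives $\partial_t\bar u,\nabla\bar u,D^2\bar u$, see \cite[Ch.~V, Thm.~8.1]{LSU}. By the maximum principle $\eps\le\bar u\le\eps+\|f\|_\infty$, so $\bar u$ is a regular solution.

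The difference $w$ of two regular solutions satisfies $\partial_tw=\partial_{ij}(\tilde a_{ij}w)$, with a nonnegative matrix $\tilde a$ of class $C^2_b$ in $x$. Kato's inequality gives $\partial_t|w|\le\partial_{ij}(\tilde a_{ij}|w|)$. Test with $\exp(-\delta\sqrt{1+|x|^2})$, apply Gronwall's lemma and let $\delta\to0$. This yields
\begin{equation}\label{contr}
\|w(t)\|_1\le\|w(0)\|_1 .
\end{equation}
Comparison with the constant solution $\eps$ completes the proof of (i).

(ii) Take $f_n\in C_c^\infty(\R^d)$ with $0\le f_n\le\|u_0\|_\infty$ and $f_n\to u_0$ in $L^1$. Let $u_n$ be the regular solution with datum $f_n+1/n$. By \eqref{contr}, applied to translates, the functions $u_n(t)$ form a relatively compact set in $L^1_{\rm loc}(\R^d)$. By the equation, the maps $t\mapsto\int u_n(t)\varphi\,dx$ are uniformly Lipschitz for each $\varphi\in C_c^2(\R^d)$. So a subsequence converges in $L^1_{\rm loc}(\R^d)$ for every $t$. The limit $u$ is bounded, has mass at most one and satisfies \eqref{weak}. Since $|A(u)|\le Cu$, it is a probability solution.

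To find $\Omega$ we use De Giorgi's iteration. Let $(t_0,x_0)\in(0,T)\times\R^d$ be a Lebesgue point of $u$ with value $4\ell>0$. For $b\in(\ell,2\ell]$ put $y_b:=(b-\max(u_n,\ell))_+$. Test the equation for $u_n$ with $(b-u_n)_+\zeta^2$, where $0\le\zeta\le1$ is a cutoff function in $(0,T)\times\R^d$. Apply the Cauchy--Schwarz inequality for the form $A'(u_n)$. Since $A'$ is bounded on $(0,2\ell]$ and uniformly positive on $[\ell,2\ell]$, we obtain
$$\sup_t\int y_b^2\zeta^2dx+\iint|\nabla(y_b\zeta)|^2\le C\iint_{\{u_n<b\}}\big(|\nabla\zeta|^2+|\partial_t\zeta|\big),$$
with $C$ independent of $n$ and $b$. Let $b_j:=\ell(1+2^{-j})$, $r_j:=r(1+2^{-j})$ and
$$Y_j:=r^{-d-2}\big|\{u_n<b_j\}\cap Q_{r_j}(t_0,x_0)\big| .$$
On $\{u_n<b_{j+1}\}$ we have $y_{b_j}\ge2^{-j-1}\ell$. So H\"older's inequality and the parabolic Sobolev inequality \cite[Ch.~II, \S3]{LSU} give $Y_{j+1}\le C16^jY_j^{1+2/(d+2)}$. Hence $Y_j\to0$ if $Y_0$ is below a constant independent of $r$ and $n$. This is the case for a small fixed $r$ and all large $n$.

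It follows that $u_n\ge\ell$ on $Q_r(t_0,x_0)$. There the equations are uniformly parabolic, so the $u_n$ are locally uniformly H\"older continuous \cite[Ch.~III, Thm.~10.1]{LSU}. Thus $u$ has a continuous version $\ge\ell$ on this cube. Let $\Omega$ be the union of all these cubes.
\end{proof}

\section{Optimal partial transport}
For the Euclidean cost and finite measures, the duality theory is due to \cite{CM}. We include the short proof in our setting.

\begin{proof}[Proof of Lemma \ref{Lem-OT}]
(i) Removing the part of a plan on $\{c>\kappa\}$ lowers its cost. The plans carried by $\{c\le\kappa\}$ form a tight and weakly closed set, on which the cost is continuous. So an optimal plan $\pi$ exists. Using it as a competitor for $D_{2\kappa}$ gives $D_{2\kappa}\le2D_\kappa-\int c\,d\pi$.

(ii) For an admissible pair with $\psi\in L^1$,
\begin{equation}\label{gap}
\begin{split}
D_\kappa-\int\phi\,d\mu+\int\psi\bar u\,dx={}&\int\big(c(x,y)-\phi(x)+\psi(y)\big)d\pi\\
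&+\int(\kappa-\phi)\,d(\mu-\pi_1)+\int\psi\,d(\bar u\,dx-\pi_2).
\end{split}
\end{equation}
All three terms on the right are nonnegative.

For the converse inequality, first replace $\bar u\,dx$ by its restriction $\sigma_R$ to the ball of radius $R$. This does not decrease $D_\kappa$. Add an isolated point $\dagger$ to $\R^d$, and set $c(x,\dagger)=\kappa$ for $x\in\R^d$ and $c(\dagger,\cdot)=0$. The problem becomes the usual transport problem between $\mu+\sigma_R(\R^d)\delta_\dagger$ and $\sigma_R+\delta_\dagger$. Kantorovich duality \cite[Thm.~5.10]{Vi} provides bounded continuous potentials $\tilde\phi,\tilde\psi$ which are optimal up to $1/R$. Then $\phi_R:=\tilde\phi-\tilde\psi(\dagger)$ and $\psi_R:=\tilde\psi-\tilde\phi(\dagger)$ form an admissible pair, and
$$\int\phi_R\,d\mu-\int\psi_R\,d\sigma_R\ge D_\kappa-1/R .$$

Replace $\phi_R$ by $\min\{\kappa,\inf_y(\psi_R(y)+c(\cdot,y))\}$, and then $\psi_R$ by $\sup_x(\phi_R(x)-c(x,\cdot))$. The pair stays admissible, its value does not decrease, and both functions now take values in $[0,\kappa]$. Only pairs with $c(x,y)\le\kappa$ matter in the infimum and the supremum. So $\phi_R$ is semiconcave, $\psi_R$ is semiconvex, and both are Lipschitz, with uniform constants. A subsequence converges locally uniformly as $R\to\infty$. By Fatou's lemma the limit $(\phi,\psi)$ is a maximizer, and $\int\psi\bar u\,dx\le\kappa$.

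(iii) The plan which leaves $\mu\wedge\bar u\,dx$ in place gives $D_\kappa\le\kappa\,(\mu-\bar u\,dx)_+(\R^d)$. Conversely, let $f\in C_c^1(\R^d;[0,1])$. The pair $\phi=\kappa f-C\kappa^2\|\nabla f\|_\infty^2$, $\psi=\kappa f$ is admissible. Hence $\liminf_{\kappa\to0}D_\kappa/\kappa\ge\int f\,d(\mu-\bar u\,dx)$, and we take the supremum over $f$.

(iv) For the maximizer, all terms in \eqref{gap} vanish. So $\pi_1=\mu$ on $\{\phi<\kappa\}$, $\pi_2=\bar u\,dx$ on $\{\psi>0\}$, and $c(x,y)=\phi(x)-\psi(y)\le\kappa$ holds $\pi$-a.e. Both marginals of $\pi$ are absolutely continuous. Therefore, for $\pi$-a.e.\ $(x,y)$, the nonnegative function $c(x,y)-\phi(x)+\psi(y)$ vanishes and is twice differentiable at $(x,y)$. This gives $H,H'\ge0$ and
\begin{equation}\label{first}
\nabla\phi(x)=\nabla_xc(x,y),\qquad\nabla\psi(y)=-\nabla_yc(x,y).
\end{equation}
Recall that $c_{xy}=-g+O(|x-y|)$. So if $\kappa_0$ is small, in the region $|x-y|^2\le C\kappa_0$ the first equation has a unique solution $y$, which is a $C^1$-function of $(x,\nabla\phi(x))$. We call it $\mathcal T(x)$. Likewise the second equation determines $x=\mathcal T'(y)$.

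If $x\notin E$ or $y\notin F$, one of the gradients in \eqref{first} vanishes. Then $x=y$ and $\phi(x)=\psi(y)$. Hence $x\in E$ if and only if $y\in F$, for $\pi$-a.e.\ $(x,y)$. This identifies the marginals of $\pi'$.

The map $\mathcal T$ is approximately differentiable a.e., and \eqref{first} gives $c_{xy}\,D\mathcal T=-H$. Up to a null set, its domain is a countable union of sets on which it is Lipschitz. For every Borel subset $G\subseteq E$ of such a set, the area formula yields
$$\int_Gu\,dx=\pi\big(G\times\mathcal T(G)\big)\le\int_{\mathcal T(G)}\bar u\,dy\le\int_G\bar u(\mathcal T(x))\,|\det D\mathcal T(x)|\,dx .$$
This is the bound for $\det H$. The same argument for $\mathcal T'$ on $F$ gives the bound for $\det H'$.
\end{proof}

\end{document}
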